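\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\numberwithin{equation}{section}

\def\SS{{\mathbb S}}
\def\RR{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\UU{{\mathcal U}}
\def\Ric{{\mathrm{Ric}}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}

\title[On the dynamics of the $k$--Yamabe flow]{On the dynamics of the $k$--Yamabe flow: compact solitons, periodic orbits and chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $3\leq k\leq n$ and $n\geq 6$, the $k$--Yamabe flow on $\SS^n$ reproduces any smooth dynamical system on a ball of $\RR^{n-4}$, with arbitrary precision, along an attracting family of metrics arbitrarily close to the round one. In the same range of $k$ and $n$ we construct nontrivial compact $k$--Yamabe solitons with positive curvature, stable periodic orbits, and open sets of initial metrics from which the flow does not even subconverge. For $n\geq 7$ the flow is chaotic.
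\end{abstract}

\maketitle

\centerline{\bf AMS subject classification: 53C18, 53C25, 53E99, 35K55, 37L10}

\section{Introduction}

A family of metrics $g(t)$ on a compact manifold $M^n$ is said to evolve by the {\em $k$--Yamabe flow} if
\begin{equation}\label{flow}
\partial_t g\,=\,-\big(F(g)-\overline{F}(g)\big)\,g\,,
\end{equation}
where $F=\log\sigma_k$ and the bar denotes the mean value. Here $\sigma_k$ is the $k$--th elementary symmetric function of the Schouten endomorphism
$$
A\,=\,\tfrac{1}{n-2}\big(\Ric-\tfrac{R}{2(n-1)}\,I\big)\,.
$$
More generally, we allow $F=\psi(\sigma_k/\sigma_l)$, with $0\leq l<k\leq n$, $\sigma_0=1$, and $\psi$ a smooth function with $\psi'>0$. All these flows preserve the volume and the conformal class, and they are parabolic near the unit round metric $g_o$ of $\SS^n$. The choice $F=R$ gives Hamilton's Yamabe flow. The solutions with $F=\sigma_k$ which move by diffeomorphisms are the compact {\em $k$--Yamabe solitons}.

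The purpose of this paper is to decide whether such flows can have any recurrent behavior other than their stationary points. We show that for $k\geq3$ they can, and that this behavior is essentially arbitrary.

The convergence theory of the Yamabe flow was developed by many authors, see~\cite{ye,brendle1,brendle2}. The $k$--Yamabe flow was introduced by Guan and Wang~\cite{gw}. They proved that on a locally conformally flat manifold, for admissible initial data and $k\neq n/2$, it exists for all time and $\sigma_k$ tends to a constant (see~\cite{bv} for $k=n/2$). At the end of their paper they asked whether local conformal flatness can be dropped. For $k=2$, related flows were used without this assumption in~\cite{gewang,stw}, and we refer to~\cite{gww} for recent developments. As for solitons, Catino, Mantegazza and Mazzieri~\cite{cmm} deduced from their description of conformal gradient solitons that compact gradient $k$--Yamabe solitons with $\Ric\geq0$ have constant $\sigma_k$. The curvature hypothesis was removed by Tokura and Batista~\cite{tb}, and locally conformally flat solitons are studied in~\cite{bhs,es}.

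The equation $\sigma_k=\mathrm{const}$ is variational when $k\leq2$ or the metric is locally conformally flat~\cite{via}, and Branson and Gover~\cite{bg} showed that it is not variational otherwise. This alone does not exclude a Lyapunov function of some other kind. The following theorem does, in a strong sense.

\begin{teo}\label{main}
Let $n\geq6$, $3\leq k\leq n$, and let $F=\psi(\sigma_k/\sigma_l)$ be as above. Let $Y$ be any smooth vector field on the closed unit ball $B\subset\RR^{n-4}$ pointing strictly inward along $\partial B$. Fix an integer $r\geq1$, a number $\eta>0$ and a $C^\infty$ neighborhood $\UU$ of $g_o$. Then there are a vector field $\widetilde Y$ with $\|\widetilde Y-Y\|_{C^r(B)}<\eta$, a constant $\kappa>0$ and a map $\iota:B\to\UU$ with the following properties.
\begin{itemize}
\item[(1)] The metrics $\iota(x)$ are smooth, lie in one conformal class and have the volume of $g_o$. The map $\iota$ is a $C^r$ embedding into the space of $C^2$ metrics.
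\smallskip
\item[(2)] For every integral curve $x(t)$ of $\widetilde Y$, the metrics $g(t)=\iota(x(\kappa t))$ solve~\eqref{flow}.
\smallskip
\item[(3)] Every solution of~\eqref{flow} with this conformal class and volume which starts close enough to $\iota(B)$ exists for all $t\geq0$ and remains in $\UU$. Its $C^2$ distance from $\iota(B)$ decays exponentially.
\end{itemize}
\end{teo}

The boundary condition is harmless, since any vector field on a smaller ball extends to one which satisfies it. We do not treat the dimensions $n=3,4,5$, and we do not claim that $n-4$ is optimal.

The proof starts from the family of round metrics conformal to $g_o$. When the conformal class is perturbed, the flow moves slowly along a nearby family. This motion is a gradient flow to second order in the perturbation. We arrange for the second order term to cancel, and we show that for $k\geq3$ the third order term supplies all the non--gradient directions. Reductions of this type for the stationary equation were used by Ambrosetti and Malchiodi~\cite{am} and by Brendle~\cite{brendle3}; see~\cite{dlw} for $\sigma_2$. From~\cite{brendle3} we borrow the idea of using perturbations which annihilate the gradient of the conformal factor. The strategy of prescribing jets on a center manifold comes from the work of Pol\'a\v cik~\cite{pol} on semilinear equations. A universality result in the same spirit is known for the Euler equations~\cite{tdl}.

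Section~\ref{s_proof} contains the proof of Theorem~\ref{main}. In Section~\ref{s_app} we construct nontrivial compact $k$--Yamabe solitons (Theorem~\ref{soliton}), we show that the answer to the question of Guan and Wang is negative on an open set of metrics (Theorem~\ref{open}), and we exhibit chaotic solutions (Corollary~\ref{chaos}).

\section{Proof of Theorem~\ref{main}}\label{s_proof}

We regard symmetric tensors as endomorphisms and write $E$ for the trace--free part of $A$. A {\em TT tensor} is one with zero trace and zero divergence. Varying a metric $\gamma$ in the direction $h$ means differentiating along $\gamma(e^{\eps h}\cdot,\cdot)$ at $\eps=0$. For a positive function $v$ one has
$$
A(v^{-2}\gamma)\,=\,v^2A(\gamma)+v\Hess_\gamma v-\tfrac12|dv|_\gamma^2\,I\,.
$$
Hence, if $\dot A$ is the variation of $A(\gamma)$ in the direction $h$, the variation of $A(v^{-2}\gamma)$ is
\begin{equation}\label{var}
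v^2\dot A-v\,\big(h\circ\Hess v+\Gamma v\big)+\tfrac12\,h(\nabla v,\nabla v)\,I\,,
\end{equation}
where $(\Gamma v)_{ij}=\Gamma_{ijp}\nabla^pv$ and $\Gamma_{ijp}=\frac12(\nabla_ih_{jp}+\nabla_jh_{ip}-\nabla_ph_{ij})$.

Let $\HH^{n+1}$ be the hyperboloid $\xi_0=(1+\xi_1^2+\dots+\xi_{n+1}^2)^{1/2}$, with coordinates $\xi_1,\dots,\xi_{n+1}$ and origin $o$. It parametrizes the unit round metrics
$$
g_\xi\,=\,v_\xi^{-2}g_o\,,\qquad v_\xi(x)\,=\,\xi_0-\textstyle\sum_{i\geq1}\xi_ix_i\,.
$$
After rescaling time we may assume that the differential of $F$, as a function of $A$, equals $2\tr$ at $A=I/2$.

\medskip

{\bf Step 1: reduction to a center manifold.} We use the center manifold theorem of Da Prato and Lunardi (\cite{dpl}, \cite[Section~9.2]{lun}) in the following form. Let $\mathcal A$ be a sectorial operator, with continuous interpolation spaces $Z_0=D_{\mathcal A}(\theta)$ and $Z_1=D_{\mathcal A}(\theta+1)$. Suppose that $0$ is a semisimple eigenvalue of finite multiplicity and that the rest of the spectrum lies in a half--plane $\{\mathrm{Re}\leq-c_*<0\}$. Let $\mathcal N:Z_1\to Z_0$ be smooth near $0$, with $\mathcal N(0)=0$ and $\mathcal N'(0)=0$. Then the equation $u'=\mathcal Au+\mathcal N(u)$ has a locally invariant graph over a neighborhood of $0$ in $\ker\mathcal A$, with any prescribed finite number of derivatives. A solution with small initial datum exists as long as its component in $\ker\mathcal A$ stays small, and its vertical distance $e(t)$ from the graph, measured in $Z_1$, satisfies
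\begin{equation}\label{attr}
e(t)\,\leq\,C\exp(-ct)\,e(0)\,.
\end{equation}
In particular, the graph contains all small equilibria. It is obtained as the unique fixed point of a contraction, after a cutoff in $\ker\mathcal A$. With an invariant cutoff it therefore inherits the isometric linear symmetries of the equation.

Fix $m\geq2$ such that $\UU$ contains all the smooth metrics sufficiently $C^m$--close to $g_o$, and fix $\alpha\in(0,1)$. We write the metrics conformal to a given $\gamma$, and of the same volume, as $g=e^{2u+2c(u,\gamma)}\gamma$. Here $u$ has zero $g_o$--mean and $c(u,\gamma)$ is a normalizing constant. If $\Pi$ subtracts the $g_o$--mean, the flow becomes
\begin{equation}\label{equ}
\partial_tu\,=\,-\tfrac12\,\Pi\,F\big(e^{2u+2c(u,\gamma)}\gamma\big)\,.
\end{equation}
Given finitely many smooth TT tensors $h_i$ on $(\SS^n,g_o)$, we take
$$
\gamma\,=\,\gamma_\tau\,=\,g_o(e^{h(\tau)}\cdot,\cdot)\,,\qquad h(\tau)=\textstyle\sum_i\tau_ih_i\,,
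$$
which has the volume form of $g_o$, and we adjoin the equation $\partial_t\tau=0$. The right hand side of~\eqref{equ} is a smooth map between the little H\"older spaces of orders $m+2+\alpha$ and $m+\alpha$, which are continuous interpolation spaces for the Laplacian. Since TT tensors do not change $\sigma_1$ to first order, the linearization at the origin is $(u,\tau)\mapsto(\Delta u+nu,0)$. Its kernel consists of the first spherical harmonics and the parameters, and the rest of its spectrum is at most $-(n+2)$. So the theorem applies.

At $\tau=0$ the graph contains the equilibria $g_\xi$, for $\xi$ near $o$. Their projection to the first harmonics is an $O(n+1)$--equivariant local diffeomorphism, so we can use $\xi$ as a coordinate on that space. We obtain metrics $g(\xi,\tau)$ conformal to $\gamma_\tau$, with $g(\xi,0)=g_\xi$, and vector fields $V_\tau$ near $o$, with $V_0=0$, such that $g(\xi(t),\tau)$ solves~\eqref{flow} whenever $\xi'=V_\tau(\xi)$. Each of these metrics lies on a solution defined on an open time interval, hence it is smooth by parabolic regularity. It belongs to $\UU$ if $(\xi,\tau)$ is near $(o,0)$. If $\Phi\in O(n+1)$ preserves all the $h_i$, then
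\begin{equation}\label{equiv}
\Phi_*\,g(\xi,\tau)=g(\Phi\xi,\tau)\,,\qquad \Phi_*V_\tau=V_\tau\,.
\end{equation}
As the graph has as many derivatives as we wish, the expansions in $\tau$ below hold together with any fixed number of derivatives in $\xi$.

\medskip

{\bf Step 2: the reduced vector field up to third order.} For a vector $\Xi$ tangent to $\HH^{n+1}$, define the function $\phi_\Xi$ by $\partial_\Xi g=2\phi_\Xi\,g$, where $g=g(\xi,\tau)$. It has zero mean, since the volume is constant. At $\tau=0$ it equals $-\partial_\Xi\log v_\xi$, a first eigenfunction of $g_\xi$. Thus
$$
G_\tau(\Xi,\Xi')\,=\,\int_{\SS^n}\phi_\Xi\,\phi_{\Xi'}\,dV_g
$$
is a Riemannian metric near $o$, and $G_0$ is a constant multiple of the hyperbolic metric. The flow equation reads $2\phi_{V_\tau}=-(F-\overline F)$. Therefore the one--form $\Theta_\tau=G_\tau(V_\tau,\cdot)$ is given by
\begin{equation}\label{theta}
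\Theta_\tau(\Xi)\,=\,-\frac12\int_{\SS^n}F\,\phi_\Xi\,dV_g\,.
\end{equation}

Let a dot denote the derivative along $\eps\mapsto\eps\tau$ at $\eps=0$, with $\xi$ fixed. The function $\dot\sigma_1$ has zero mean, because $g_\xi$ is critical for the total scalar curvature at fixed volume. It is also orthogonal to the first eigenfunctions $\phi$, because they lie in the kernel of $\phi\mapsto\Hess\phi-(\Delta\phi)I-\phi\,\Ric$, the adjoint of the linearized scalar curvature. Differentiating the flow equation gives $\phi_{\dot V}=-\dot\sigma_1$, so both sides vanish. Consequently, with $h=h(\tau)$,
\begin{equation}\label{first}
s\,:=\,\sigma_1-\tfrac n2\,=\,O(|\tau|^2)\,,\qquad E\,=\,E_\xi h+O(|\tau|^2)\,.
\end{equation}
Here $E_\xi h$ is the variation of $A(g_\xi)$ in a direction $h+2wI$, where the function $w$ is chosen to make this variation trace--free. The term $2wI$ contributes $-\Hess w-wI$. Hence $w$ is determined up to a first eigenfunction, and $E_\xi h$ does not depend on its choice.

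We now insert $t=\frac12+\frac sn$ in the identity $\sigma_k(tI+E)=\sum_j\binom{n-j}{k-j}t^{k-j}\sigma_j(E)$, and we use $\sigma_2(E)=-\frac12|E|^2$ and $\sigma_3(E)=\frac13\tr E^3$. By~\eqref{first},
$$
\tfrac12F\,=\,\mathrm{const}+s-a\,|E|^2+b\,\tr E^3+O(|\tau|^4)\,,
$$
where
$$
a=\frac{k+l-1}{n-1}>0\,,\qquad b=\frac{4\,\big(k(k-1)(k-2)-l(l-1)(l-2)\big)}{3\,(k-l)(n-1)(n-2)}>0\,.
$$
The positivity of $b$ is the reason for the hypothesis $k\geq3$. Since $\sigma_2=\mathrm{const}+\frac{n-1}2s-\frac12|E|^2+O(|\tau|^4)$, we can also write
$$
\tfrac12F\,=\,\mathrm{const}+\big(1-(n-1)a\big)\sigma_1+2a\,\sigma_2+b\,\tr E^3+O(|\tau|^4)\,.
$$
For $j=1,2$ and in every conformal class one has $\partial_\Xi\int\sigma_j\,dV_g=(n-2j)\int\sigma_j\phi_\Xi\,dV_g$, see~\cite{via}. So~\eqref{theta} becomes $\Theta_\tau=-d\mathcal F+\omega_h+O(|\tau|^4)$, where
\begin{gather}
\mathcal F\,=\,\frac{1-(n-1)a}{n-2}\int\sigma_1\,dV_g+\frac{2a}{n-4}\int\sigma_2\,dV_g\,,\nonumber\\
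\omega_h\,=\,b\int_{\SS^n}\tr\big((E_\xi h)^3\big)\;d_\xi\log v_\xi\;dV_{g_\xi}\,.\label{omega}
\end{gather}
Moreover,
$$
\mathcal F=\mathrm{const}+c_0\int s\,dV_g-\frac{a}{n-4}\int|E|^2dV_g+O(|\tau|^4)\,,\qquad c_0=\frac1{n-2}+\frac{2(n-1)a}{(n-2)(n-4)}\,.
$$
Along $g=g(\xi,\eps\tau)$ the volume is fixed and $R=n(n-1)+O(\eps^2)$. Hence
$$
\frac{d}{d\eps}\int R\,dV_g=-\int\big\langle\Ric-\tfrac R2g,\partial_\eps g\big\rangle\,dV_g=-(n-2)\,\eps\int\langle E_\xi h,h\rangle\,dV_{g_\xi}+O(\eps^2)\,.
$$
It follows that $\mathcal F=\mathrm{const}-Q_h+O(|\tau|^3)$, where
\begin{equation}\label{Q}
Q_h(\xi)\,=\,c_1\int_{\SS^n}\langle E_\xi h,h\rangle\,dV_{g_\xi}+c_2\int_{\SS^n}|E_\xi h|^2\,dV_{g_\xi}
\end{equation}
with the positive constants $c_1=\frac{(n-2)c_0}{4(n-1)}$ and $c_2=\frac a{n-4}$. We have proved that
\begin{equation}\label{expansion}
\Theta_\tau\,=\,d\big(Q_{h(\tau)}+C_\tau\big)+\omega_{h(\tau)}+O(|\tau|^4)\,,
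\end{equation}
for some function $C_\tau=O(|\tau|^3)$.

\medskip

{\bf Step 3: the quadratic term is superharmonic.} We claim that
\begin{equation}\label{super}
\Delta_{\HH^{n+1}}Q_h(o)<0\qquad\hbox{for every TT tensor $h\neq0$ on $(\SS^n,g_o)$.}
\end{equation}
In this step all norms and products are those of $L^2(g_o)$. By the formula for the linearized Ricci tensor~\cite[Theorem~1.174]{besse}, we have $E_oh=\frac1{2(n-2)}(\nabla^*\nabla h+2h)$, and this tensor is TT by the Bianchi identity.

Let $x$ be one of the $n+1$ coordinate functions, so that $v=\cosh t+x\sinh t$ describes a unit speed geodesic through $o$. The tensor $S_x=xh-\Gamma x$ is trace--free, and~\eqref{var} equals
$$
v^2E_oh+v\sinh t\;S_x+\tfrac12\sinh^2t\;h(\nabla x,\nabla x)\,I\,.
$$
Its trace is $O(t^2)$. So we can take $w=O(t^2)$, and then $E_\xi h$ differs from $v^2E_oh+v\sinh t\,S_x$ by the trace--free Hessian of $w$. As $h$ and $E_oh$ are orthogonal to all Hessians at $t=0$, this difference contributes only $O(t^3)$ to~\eqref{Q}. Up to this error, the two integrals in~\eqref{Q} are
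\begin{align*}
I_1&=\int\Big(v^{2-n}\langle E_oh,h\rangle+v^{1-n}\sinh t\,\langle S_x,h\rangle\Big)dV_{g_o}\,,\\
I_2&=\int\Big(v^{4-n}|E_oh|^2+2v^{3-n}\sinh t\,\langle E_oh,S_x\rangle+v^{2-n}\sinh^2t\,|S_x|^2\Big)dV_{g_o}\,.
\end{align*}
We differentiate twice at $t=0$ and sum over $x$, using $\sum x^2=1$, $\sum x\,dx=0$ and $\sum dx\otimes dx=g_o$. This gives
\begin{align*}
\Delta I_1&=-2(n-2)\,(E_oh,h)-2(n-1)\|h\|^2\,<\,0\,,\\
\Delta I_2&=-4(n-4)\|E_oh\|^2-4(n-3)\,(E_oh,h)+2\|h\|^2+2\|\Gamma\|^2\,.
\end{align*}
Commuting derivatives, one finds $\int\nabla_ih_{jp}\nabla_jh_{ip}=-n\|h\|^2$. Hence $2\|\Gamma\|^2=\frac32\|\nabla h\|^2+n\|h\|^2$. Expanding the square of $\nabla_ih_{jp}+\nabla_jh_{pi}+\nabla_ph_{ij}$, we also get $\|\nabla h\|^2\geq2n\|h\|^2$, and so $\|E_oh\|\geq\frac{n+1}{n-2}\|h\|\geq\|h\|$. Finally, for $n\geq6$,
$$
4(n-3)\,(E_oh,h)=\tfrac{2(n-3)}{n-2}\big(\|\nabla h\|^2+2\|h\|^2\big)\geq\tfrac32\|\nabla h\|^2+3\|h\|^2\,.
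$$
Therefore $\Delta I_2\leq\big(n-1-4(n-4)\big)\|h\|^2<0$, which proves~\eqref{super}.

\medskip

{\bf Step 4: a class of explicit perturbations.} Put $d=n-4$ and write $x=(x',x'')\in\RR^d\times\RR^5$. Split the coordinates of $\HH^{n+1}$ in the same way, and let $\HH^d=\{\xi''=0\}$. The map
$$
x\longmapsto(y,z)=\Big(\frac{(1,x')}{|x''|},\frac{x''}{|x''|}\Big)
$$
identifies $\SS^n\cap\{x''\neq0\}$ with $\HH^d\times\SS^4$. For $\xi\in\HH^d$ we have $v_\xi=\rho/y_0$ and
$$
g_\xi\,=\,\rho^{-2}\big(g^{\HH^d}+g^{\SS^4}\big)\,,\qquad\rho(\xi,y)=\xi_0y_0-\xi'\cdot y'=\cosh\mathrm{dist}(\xi,y)\,.
$$
By a {\em vertical tensor} we mean a smooth, compactly supported family $y\mapsto h(y)$ of TT tensors of $\SS^4$, extended by zero on $T\HH^d$. It is a smooth tensor on $\SS^n$, and it is TT for the product metric. Since $h(\nabla\rho)=0$, it is also TT for $g_o$.

For the product metric, the variation of $A$ in such a direction is $\frac1{2(n-2)}Lh$, with $L=\nabla^*\nabla+2$. Moreover $h\circ\Hess\rho=0$ and $\Gamma\rho=-\frac12\nabla_{\nabla\rho}h$. Hence~\eqref{var} is already trace--free, we can take $w=0$, and
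\begin{equation}\label{local}
E_\xi h\,=\,\frac{\rho^2}{2(n-2)}\,Lh+\frac\rho2\,\nabla_{\nabla\rho}h\qquad\hbox{for all }\xi\in\HH^d\,.
\end{equation}
Unless otherwise stated, $Q_h$ and $\omega_h$ will be restricted to $\HH^d$ from now on. As~\eqref{local} is a local formula, they are {\em additive over vertical tensors with disjoint supports}. They do not change when $h$ is moved by an element of $O(5)$, while $Q_{-h}=Q_h$ and $\omega_{-h}=-\omega_h$.

Let $U\subset\SS^4$ be a small ball. Let $R_\beta$ be the rotation by the angle $\beta$ in a plane orthogonal to the center of $U$, and let $Z$ be its generator. We claim that there is a TT tensor $H$ of $\SS^4$, supported in $U$, with
\begin{equation}\label{cubic}
\int_{\SS^4}\tr\big((\mathcal L_Z^2H)^2\,\mathcal L_ZH\big)\,\neq\,0\,.
\end{equation}
Take stereographic coordinates centered in $U$, in which $g^{\SS^4}=\Omega^2\delta$ and $Z=\partial_\vartheta$, with $\vartheta$ the polar angle of the first two coordinates. Let $W$ be the constant algebraic Weyl tensor whose curvature operator is diagonal, with $W_{1212}=W_{3434}=2$ and the other coordinate sectional curvatures equal to $-1$. By a classical construction, $H^i_j=\Omega^{-4}W_{ipjq}\partial_p\partial_qf$ is TT for every function $f$. Indeed, $W_{ipjq}\partial_p\partial_qf$ is TT for the flat metric by the symmetries of $W$, and the TT condition is conformally covariant.

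Choose $f=f_0\,P(\nu\vartheta)$, where $\nu$ is a large integer and $P$ is the periodic function with $P'''(t)=\cos t+\cos2t$ and zero mean. The bump function $f_0\geq0$ is supported near a point of $U$ where $\nabla\vartheta$ is parallel to the first axis. At that point $W_\vartheta=W(\cdot,\nabla\vartheta,\cdot,\nabla\vartheta)$ is a positive multiple of $\mathrm{diag}(0,2,-1,-1)$, so we may assume $\tr W_\vartheta^3>0$ on the support of $f_0$. We have
$$
\mathcal L_Z^jH=\nu^{2+j}\,\Omega^{-4}f_0\,P^{(2+j)}(\nu\vartheta)\,W_\vartheta+O(\nu^{1+j})\,,
$$
and the mean value of $(P'''')^2P'''$ is $3/4$. Hence the integral in~\eqref{cubic}, divided by $\nu^{11}$, has a positive limit. This proves the claim.

With $H$ fixed, consider the vertical tensors
\begin{equation}\label{hN}
h^N(y)\,=\,\chi(y)\,R_{N\theta(y)}^*H\,,\qquad N\in\mathbb N\,,
\end{equation}
supported in $\HH^d\times U$. Here $\chi\in C_c^\infty(\HH^d)$, and $\theta$ is a smooth function near the support of $\chi$, with values in $\RR$ or in $\RR/2\pi\mathbb Z$. As $N\to\infty$,
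\begin{align*}
Lh^N&=-N^2\chi\,|d\theta|^2\,R_{N\theta}^*\mathcal L_Z^2H+O(N)\,,\\
\nabla_{\nabla\rho}h^N&=N\chi\,\langle d_y\rho,d\theta\rangle\,R_{N\theta}^*\mathcal L_ZH+O(1)\,.
\end{align*}
We insert~\eqref{local} in~\eqref{omega} and~\eqref{Q}. The term of $\omega_{h^N}$ containing $\tr((Lh^N)^3)$ is a superposition of the forms $\rho^{5-n}d_\xi\rho$, with weights independent of $\xi$. It is therefore an exact form $df_N$. In the remaining terms we keep the leading power of $N$, and we find
\begin{align}
N^{-4}\,Q_{h^N}&\longrightarrow c_3\int_{\HH^d}\chi^2|d\theta|^4\,\rho^{4-n}\,dy\,,\label{limQ}\\
N^{-5}\big(\omega_{h^N}-df_N\big)&\longrightarrow c_4\int_{\HH^d}\chi^3|d\theta|^4\,\rho^{4-n}\langle d_y\rho,d\theta\rangle\,d_\xi\rho\;dy\,,\label{limomega}
\end{align}
locally smoothly in $\xi$. By~\eqref{cubic}, we have $c_3>0$ and $c_4\neq0$.

\medskip

{\bf Step 5: the perturbations span all jets.} Fix an integer $D\geq1$. Let $J$ be the space of $D$--jets at $o$ of one--forms on $\HH^d$, and let $J_0\subset J$ consist of the jets of exact forms. We use the same symbol for a form and its jet, and we write $[\,\cdot\,]$ for the class in $J/J_0$. With $\rho_y=\rho(\cdot,y)$, we claim that:
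\begin{itemize}
\item[(a)] for every $q>0$, the functions $\rho_y^{-q}$, $y\in\HH^d$, span the jets of functions at $o$ of any given order;
\item[(b)] every element of $J_0$ is a nonnegative combination of the forms $d\rho_y^{4-n}$;
\item[(c)] the classes $[\rho^{4-n}(\partial_e\rho)\,d_\xi\rho]$, with $y\in\HH^d$ and $e\in T_y\HH^d$, span $J/J_0$.
\end{itemize}

For (a), write $y_0^q\rho^{-q}=\xi_0^{-q}\big(1-\frac{\xi'}{\xi_0}\cdot\frac{y'}{y_0}\big)^{-q}$ and expand in powers of $y'/y_0$. No coefficient of the binomial series vanishes. So a functional annihilating all the $\rho_y^{-q}$ annihilates $\xi_0^{-q}$ times every monomial in the coordinates $\xi'/\xi_0$, and it is zero.

If (b) fails, there is a nonzero functional $\Lambda$ on $J_0$ with $\Lambda(d\rho_y^{4-n})\geq0$ for all $y$. Since $n-4=d$, the integral
$$
\int_{\HH^d}\rho^{4-n}\,dy\,=\,|\SS^{d-1}|\int_0^\infty\frac{\sinh^{d-1}t}{\cosh^dt}\,dt
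$$
is finite and independent of $\xi$. It can be differentiated under the integral sign, because all $\xi$--derivatives of $\rho$ near $o$ are $O(\rho)$, uniformly in $y$. Hence $\int\Lambda(d\rho_y^{4-n})\,dy=0$. The integrand must then vanish identically, and (a) gives $\Lambda=0$, a contradiction.

For (c), let $\Lambda$ be a functional on $J$ which vanishes on $J_0$ and on the given forms. Extend $\rho$ bilinearly to $\RR^{1+d}$, so that $\partial_e\rho=\rho(\xi,e)$. Then $\Lambda\big(\rho(\xi,e)\,d\rho_y^{5-n}\big)=0$ for $e\in T_y\HH^d$. The same holds for $e=y$, as the form is then exact. So it holds for every $e\in\RR^{1+d}$. By (a) with $q=n-5>0$, we get $\Lambda(\xi_i\,df)=0$ for all functions $f$ and all $i$. Subtracting the exact form $d(\xi_if)$ gives $\Lambda(f\,d\xi_i)=0$, so $\Lambda=0$.

Finitely many pairs $(y_i,e_i)$, $1\leq i\leq p$, with $e_i\neq0$, suffice for both (b) and (c). These two properties of a finite family are stable under small perturbations. Choose $\theta_i$ with $\nabla\theta_i(y_i)=e_i$, and bump functions $\chi_i\geq0$ supported very near $y_i$. Then the differentials of the integrals in~\eqref{limQ} satisfy (b), and the integrals in~\eqref{limomega} satisfy (c).

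Let $K\subset O(5)$ be the group of signed permutation matrices. Pick $2p$ congruent balls in $\SS^4$ such that all their images under the elements of $K$ are pairwise disjoint. Let $U$ be one of them, choose $H$ as in Step~4, and let $h_i^N$ be given by~\eqref{hN} with $\chi_i$, $\theta_i$ and a large $N$. By elements of $O(5)$, move $h_i^N$ over the $i$--th ball and $-h_i^N$ over the $(p+i)$--th ball, and then sum the $K$--translates of each. We obtain $K$--invariant vertical tensors $h_1,\dots,h_{2p}$ with disjoint supports. On $\HH^d$ they satisfy
$$
Q_{h(\tau)}=\sum_{i=1}^p(\tau_i^2+\tau_{p+i}^2)\,Q_{h_i}\,,\qquad\omega_{h(\tau)}=\sum_{i=1}^p(\tau_i^3-\tau_{p+i}^3)\,\omega_{h_i}\,.
$$
Furthermore, the $dQ_{h_i}$ generate $J_0$ as a convex cone and the $[\omega_{h_i}]$ span $J/J_0$.

Writing $-\sum_{i\leq p}dQ_{h_i}$ as a nonnegative combination of the $dQ_{h_i}$, we get a linear relation with strictly positive coefficients. Hence there is a point $\tau^*$, with $\tau_i^*=\tau_{p+i}^*>0$, at which the map
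$$
T(\tau)\,=\,\big(dQ_{h(\tau)},[\omega_{h(\tau)}]\big)\,\in\,J_0\times J/J_0
$$
vanishes. Since $(t_1,t_2)\mapsto(t_1^2+t_2^2,t_1^3-t_2^3)$ is a local diffeomorphism where $t_1=t_2>0$, the map $T$ is a submersion at $\tau^*$.

\medskip

{\bf Step 6: every small jet is realized.} We apply Steps~1 and~2 to $h_1,\dots,h_{2p}$. By~\eqref{equiv}, $V_\tau$ is tangent to $\HH^d$, the fixed point set of $K$. Its differential at $o$ commutes with $K$, so it acts on the factor $\RR^5$ as a scalar. By~\eqref{expansion}, the scalar corresponding to $V_{\eps\tau}$ is
$$
c_5\,\eps^2\sum_{i>d}\partial_{\xi_i}^2Q_{h(\tau)}(o)+O(\eps^3)\,,\qquad c_5>0\,,
$$
where $Q_{h(\tau)}$ is considered on all of $\HH^{n+1}$. At $\tau=\tau^*$ the second derivatives along $\HH^d$ vanish, because $T(\tau^*)=0$ and $D\geq1$. So the sum equals $\Delta_{\HH^{n+1}}Q_{h(\tau^*)}(o)$, which is negative by~\eqref{super}. We can thus fix a closed ball $\mathcal B$ around $\tau^*$ and $c_6>0$ such that this scalar is at most $-2c_6\eps^2$ for all $\tau\in\mathcal B$ and all small $\eps$.

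Let $P_*$ be a polynomial vector field on $\RR^d$ of degree at most $D$, with coefficients bounded by $\eps^4$. For $\tau\in\mathcal B$, let $j(\tau)\in J$ be the jet of $G_{\eps\tau}(V_{\eps\tau}-P_*,\cdot)$ on $\HH^d$. Fix a linear projection $\pi:J\to J_0$. By~\eqref{expansion},
$$
\big(\eps^{-2}\pi j(\tau),\,\eps^{-3}[j(\tau)]\big)\,=\,T(\tau)+O(\eps)\,,
$$
uniformly in $\tau\in\mathcal B$ and in $P_*$. As $T$ is a submersion at its zero $\tau^*$, Brouwer's theorem shows that every continuous map uniformly close to $T$ has a zero in $\mathcal B$. We now fix $\eps$ small enough. Then {\em for each such $P_*$ there is $\tau\in\mathcal B$ for which $P_*$ is the Taylor polynomial of order $D$ of $V_{\eps\tau}|_{\HH^d}$ at $o$.}

\medskip

{\bf Step 7: conclusion.} We may assume $\eta$ so small that every vector field $\eta$--close to $Y$ points strictly inward. Choose a polynomial field $Y_0$ with $\|Y_0-Y\|_{C^r(B)}<\eta/2$, and carry out Steps~5 and~6 with $D>\max\{r,\deg Y_0\}$. The coefficients of $P_*(\xi')=\delta^DY_0(\xi'/\delta)$ are $O(\delta)$. So, for every small $\delta>0$, there is $\tau\in\mathcal B$ such that $V=V_{\eps\tau}$ has Taylor polynomial $P_*$ along $\HH^d$. The derivatives of $V$ up to order $D+1$ are bounded independently of $\delta$. By Taylor's formula,
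$$
\widetilde Y(x)\,:=\,\delta^{-D}\,V(\delta x,0)\,=\,Y_0(x)+O(\delta)\qquad\hbox{in }C^r(2B)\,.
$$
For small $\delta$, statements (1) and (2) follow with $\iota(x)=g\big((\delta x,0),\eps\tau\big)$ and $\kappa=\delta^{D-1}$.

The $\RR^5$--component of $V$ vanishes on $\HH^d$. By Step~6, its product with $\xi''$ is at most $-c_6\eps^2|\xi''|^2$ on a neighborhood of $o$ which is independent of $\delta$. We take $\delta$ so small that this neighborhood contains $2\delta B\times\{0\}$. Along a solution of~\eqref{equ} starting near $\iota(B)$, the coordinate $\xi$ satisfies $\frac{d}{dt}\xi=V(\xi)+O(e(t))$. Together with~\eqref{attr}, this gives
\begin{equation}\label{track}
|\xi''(t)|+e(t)\leq C\exp(-ct)\big(|\xi''(0)|+e(0)\big)\,,\qquad\tfrac{d}{dt}\xi'=V(\xi',0)+O\big(|\xi''|+e\big)\,,
\end{equation}
as long as $\xi'\in2\delta B$. Now $V(\cdot,0)$ points strictly inward near the boundary of $\delta B$. Hence, if the initial datum is close enough to $\iota(B)$, the curve $\xi'(t)$ remains near $\delta B$, enters it and never leaves it again. So~\eqref{track} holds for all $t\geq0$. This gives (3), and Theorem~\ref{main} is proved.

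\section{Solitons and Recurrent Solutions near the Round Sphere}\label{s_app}

We now turn to the geometric consequences, first for solitons and then for the long time behavior of the flow. All the metrics below can be taken as close to $g_o$ as we wish. In particular, they have positive sectional curvature and positive definite Schouten tensor, so they are admissible for every $k$.

\subsection{Compact $k$--Yamabe Solitons}
With the normalization of~\cite{cmm}, a {\em $k$--Yamabe soliton} is a metric satisfying
\begin{equation}\label{sol}
\tfrac12\,\mathcal L_Xg\,=\,2(n-1)(\sigma_k-\lambda)\,g
\end{equation}
for some vector field $X$ and some constant $\lambda$. It is {\em shrinking} if $\lambda>0$, {\em gradient} if $X=\nabla f$, and {\em trivial} if $\sigma_k$ is constant. On a compact manifold, tracing~\eqref{sol} and integrating by parts gives
\begin{equation}\label{kw}
\int_{M^n}X(\sigma_k)\,dV_g\,=\,-2n(n-1)\int_{M^n}(\sigma_k-\lambda)^2\,dV_g\,.
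\end{equation}
So the soliton is trivial whenever the {\em Kazdan--Warner identity} $\int X(\sigma_k)\,dV_g=0$ holds for all conformal vector fields $X$. This identity is known for $k\leq2$ and for locally conformally flat metrics, see~\cite{han}.

\begin{teo}\label{soliton}
Let $n\geq6$ and $3\leq k\leq n$. Every $C^\infty$ neighborhood of the round metric of $\SS^n$ contains a nontrivial shrinking $k$--Yamabe soliton. The same is true with $\sigma_k/\sigma_l$, $l<k$, in place of $\sigma_k$.
\end{teo}

\begin{proof}
We use Steps~1, 2 and~4, taking for $F$ a positive multiple of $\sigma_k/\sigma_l$. Since $d\geq2$, we can let $\theta$ be the polar angle of $(y_1,y_2)$. Let $\HH^2\subset\HH^d$ be the plane with complex coordinate $\zeta=\xi_1+i\xi_2$, and put $\Delta'=\partial_{\xi_1}^2+\partial_{\xi_2}^2$. We have $\langle d_y\rho,d\theta\rangle=|d\theta|^2(\xi_1y_2-\xi_2y_1)$. On $\HH^2$, at $\xi=o$, we thus find
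\begin{align*}
\Delta'\rho^{4-n}&=(n-4)\,y_0^{2-n}\big((n-3)(y_1^2+y_2^2)-2y_0^2\big)\,,\\
d_\xi\big(\rho^{4-n}\langle d_y\rho,d\theta\rangle\,d_\xi\rho\big)&=-\,y_0^{4-n}|d\theta|^2(y_1^2+y_2^2)\,d\xi_1\wedge d\xi_2\,.
\end{align*}
As $n\geq6$, the first expression takes both signs on $\{y_1^2+y_2^2>0\}$. Choose nonzero cutoffs $\chi_\pm\geq0$, depending only on $y_0$ and $y_1^2+y_2^2$, supported in the parts of this set where the sign is $\pm$. Let $h_\pm$ be the sum of the corresponding tensor~\eqref{hN} and of its image under $z\mapsto-z$, with the same large $N$ in both cases. By~\eqref{limQ} and~\eqref{limomega}, the numbers
$$
q_\pm=\Delta'Q_{h_\pm}(o)\,,\qquad m_\pm=d\omega_{h_\pm}(\partial_{\xi_1},\partial_{\xi_2})(o)
$$
satisfy $q_+>0>q_-$ and $m_+m_->0$.

The tensors $h_\pm$ have disjoint supports. They are invariant under the involution of $\SS^n$ which changes the sign of $x_3,\dots,x_{n+1}$. They are also invariant under the circle action $\Phi_t$ which rotates $(x_1,x_2)$ by the angle $t$ and acts on $\RR^5$ by $R_{-Nt}$. Apply Steps~1 and~2 to the pair $h_+,h_-$. By~\eqref{equiv}, $V_\tau$ is tangent to $\HH^2$ and commutes with its rotations. Hence
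$$
V_\tau(\zeta)\,=\,\mu(\tau,|\zeta|)\,\zeta\qquad\hbox{on }\HH^2\,,
$$
with $\mu$ complex valued and continuous up to $\zeta=0$. By symmetry, $G_\tau$ is a positive multiple $c_\tau$ of the Euclidean metric on $T_o\HH^2$. Let $\tau=\eps(\cos\beta,\sin\beta)$, with $0\leq\beta\leq\pi/2$. Taking the divergence and the exterior derivative of~\eqref{expansion} on $\HH^2$ at $o$, we get
\begin{align*}
2c_\tau\,\mathrm{Re}\,\mu(\tau,0)&=\eps^2\big(q_+\cos^2\beta+q_-\sin^2\beta\big)+O(\eps^3)\,,\\
2c_\tau\,\mathrm{Im}\,\mu(\tau,0)&=\eps^3\big(m_+\cos^3\beta+m_-\sin^3\beta\big)+O(\eps^4)\,.
\end{align*}
Fix a small $\eps$ and then a small real $\zeta>0$. The imaginary part of $\mu(\tau,\zeta)$ is nonzero for all $\beta\in[0,\pi/2]$, while the real part has opposite signs at the two endpoints. So for some $\beta$ we have $\mu(\tau,\zeta)=i\mu_0$, with $\mu_0$ real and nonzero. Then
$$
g(t)\,=\,g(e^{i\mu_0t}\zeta,\tau)\,=\,(\Phi_{\mu_0t})_*\,g(\zeta,\tau)
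$$
solves~\eqref{flow} with nonzero velocity. Differentiating at $t=0$, we see that $g(\zeta,\tau)$ is a nontrivial soliton. The field $X$ is a multiple of the generator of $\Phi_t$, and $\lambda>0$ is the mean value of $\sigma_k/\sigma_l$.
\end{proof}

\begin{cor}
Let $n\geq6$ and $1\leq k\leq n$. The following statements are equivalent:
\begin{itemize}
\item[(1)] every compact $n$--dimensional $k$--Yamabe soliton is trivial;
\item[(2)] the Kazdan--Warner identity for $\sigma_k$ holds on every compact $n$--manifold;
\item[(3)] $k\leq2$.
\end{itemize}
\end{cor}

\begin{proof}
We have recalled that (3) implies (2). By~\eqref{kw}, (2) implies (1). By Theorem~\ref{soliton}, (1) implies (3).
\end{proof}

Theorem~\ref{soliton} shows that the gradient hypothesis in the triviality theorems of~\cite{cmm,tb} cannot be removed, and neither can the local conformal flatness in those of~\cite{bhs,han}. No curvature pinching can replace these assumptions. We are not aware of earlier examples of nontrivial compact $k$--Yamabe solitons.

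\subsection{Periodic and Chaotic Solutions}
The solitons above have a circle of conformal symmetries, so they lie in special conformal classes. One might still hope that the flow converges for generic data. Theorem~\ref{main} rules this out.

\begin{teo}\label{open}
Let $n$, $k$, $F$ and $\UU$ be as in Theorem~\ref{main}.
\begin{itemize}
\item[(1)] The set $\UU$ contains a nonstationary periodic orbit of~\eqref{flow}, which is exponentially stable among the metrics with its conformal class and volume.
\smallskip
\item[(2)] There is a nonempty open subset of the space of all smooth metrics on $\SS^n$ such that every solution starting in it exists for all time, remains in $\UU$ and satisfies
$$
\inf_{t\geq0}\,\int_{\SS^n}\big(F-\overline F\,\big)^2\,dV_{g(t)}\,>\,0\,.
$$
In particular, no sequence $g(t_j)$ converges in $C^2$ to a stationary metric, even up to diffeomorphisms.
\end{itemize}
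\end{teo}

\begin{proof}
Write $\zeta=x_1+ix_2$ and let $Y$ be given by $\dot\zeta=(1+i-4|\zeta|^2)\zeta$ and $\dot x_j=-x_j$ for $j\geq3$. This field points strictly inward along $\partial B$ and has a hyperbolic attracting cycle. The cycle persists for $\widetilde Y$ if $\eta$ is small. Let $\mathcal O$ be the corresponding periodic orbit of~\eqref{equ}, with background metric $\gamma$. By~\eqref{track}, along a nearby solution the coordinate $\xi'$ solves the reduced equation up to an exponentially decaying error, whose size is controlled by the initial distance from $\mathcal O$. Hence, in the norm of $Z_1$,
$$
\mathrm{dist}(u(t),\mathcal O)\,\leq\,C\exp(-ct)\,\mathrm{dist}(u(0),\mathcal O)
$$
for $u(0)$ near $\mathcal O$. This proves (1).

Choose $t_0$ with $C\exp(-ct_0)\leq1/4$. By maximal regularity and the implicit function theorem (see~\cite{ang}), the solution of~\eqref{equ} on $[0,t_0]$ is a $C^1$ function of the initial datum and of the background metric, both taken in the little H\"older class of order $m+2+\alpha$. It is therefore Lipschitz near the compact set $\mathcal O\times\{\gamma\}$. Fix a small $\delta_0>0$, and let the background metric $\gamma'$ be sufficiently close to $\gamma$. A solution starting within $\delta_0$ of $\mathcal O$ then stays within $(C+1)\delta_0$ of $\mathcal O$ on $[0,t_0]$, and it is within $\delta_0/2$ at time $t_0$. By iteration, it stays within $(C+1)\delta_0$ forever.

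The integral in (2) has a positive minimum on $\mathcal O$. If $\delta_0$ is small, it is thus bounded away from zero along all these solutions, and they remain in $\UU$. Finally, every metric $g'$ near a point $e^{2u+2c(u,\gamma)}\gamma$ of the orbit has the form $e^{2u+2c(u,\gamma')}\gamma'$ with $\gamma'$ near $\gamma$. Indeed, one takes for $\gamma'$ the constant multiple of $e^{-2u}g'$ having the volume of $g'$. So these initial data contain an open set of metrics.
\end{proof}

In the same way, any dynamical behavior which survives small perturbations of a vector field is present in the flow.

\begin{cor}\label{chaos}
Let $n$, $k$, $F$ and $\UU$ be as in Theorem~\ref{main}.
\begin{itemize}
\item[(1)] If $n\geq7$, the flow~\eqref{flow} has a compact invariant subset of $\UU$, lying in one conformal class, with positive topological entropy and infinitely many periodic orbits.
\smallskip
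\item[(2)] Every structurally stable smooth flow on a closed manifold $\Sigma$ with $2\dim\Sigma\leq n-4$, for instance every Anosov flow, is orbit equivalent to the restriction of~\eqref{flow} to an invariant subset of $\UU$. This set attracts all the nearby metrics with its conformal class and volume.
\end{itemize}
\end{cor}

\begin{proof}
For (1), suspend a Smale horseshoe in a solid torus of $\RR^3$, add contracting directions if $n>7$, and extend the result to an inward pointing field $Y$ on $B$. By the structural stability of hyperbolic sets~\cite[Section~18.2]{kh}, $\widetilde Y$ also contains a suspended horseshoe when $\eta$ is small. Its image under $\iota$ is the required set.

For (2), embed $\Sigma$ in the interior of $B$. Extend the given field to an inward pointing $Y$ which contracts the directions normal to $\Sigma$ at a sufficiently large rate. By Fenichel's theorem~\cite{fen}, $\widetilde Y$ has an attracting invariant manifold $C^1$--close to $\Sigma$. The induced vector field on $\Sigma$ is $C^1$--close to the given one, hence orbit equivalent to it. The attraction property follows from~\eqref{track}.
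\end{proof}

\begin{thebibliography}{99}

\bibitem{am} A.~Ambrosetti and A.~Malchiodi, \emph{A multiplicity result for the Yamabe problem on $S^n$}, J. Funct. Anal. \textbf{168} (1999), 529--561.

\bibitem{ang} S.~Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 91--107.

\bibitem{besse} A.~L. Besse, \emph{Einstein manifolds}, Springer, Berlin, 1987.

\bibitem{bhs} L.~Bo, P.~T. Ho and W.~Sheng, \emph{The $k$--Yamabe solitons and the quotient Yamabe solitons}, Nonlinear Anal. \textbf{166} (2018), 181--195.

\bibitem{bg} T.~Branson and A.~R. Gover, \emph{Variational status of a class of fully nonlinear curvature prescription problems}, Calc. Var. Partial Differential Equations \textbf{32} (2008), 253--262.

\bibitem{brendle1} S.~Brendle, \emph{Convergence of the Yamabe flow for arbitrary initial energy}, J. Differential Geom. \textbf{69} (2005), 217--278.

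\bibitem{brendle2} S.~Brendle, \emph{Convergence of the Yamabe flow in dimension 6 and higher}, Invent. Math. \textbf{170} (2007), 541--576.

\bibitem{brendle3} S.~Brendle, \emph{Blow--up phenomena for the Yamabe equation}, J. Amer. Math. Soc. \textbf{21} (2008), 951--979.

\bibitem{bv} S.~Brendle and J.~Viaclovsky, \emph{A variational characterization for $\sigma_{n/2}$}, Calc. Var. Partial Differential Equations \textbf{20} (2004), 399--402.

\bibitem{cmm} G.~Catino, C.~Mantegazza and L.~Mazzieri, \emph{On the global structure of conformal gradient solitons with nonnegative Ricci tensor}, Commun. Contemp. Math. \textbf{14} (2012), 1250045.

\bibitem{dpl} G.~Da Prato and A.~Lunardi, \emph{Stability, instability and center manifold theorem for fully nonlinear autonomous parabolic equations in Banach space}, Arch. Rational Mech. Anal. \textbf{101} (1988), 115--141.

\bibitem{dlw} B.~Deng, H.~Lu and J.~Wei, \emph{Blow--up phenomena for the $\sigma_2$--Yamabe equation}, arXiv:2607.11067.

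\bibitem{es} M.~F. Espinal and M.~S\'aez, \emph{On the existence and classification of $k$--Yamabe gradient solitons}, arXiv:2410.06942.

\bibitem{fen} N.~Fenichel, \emph{Persistence and smoothness of invariant manifolds for flows}, Indiana Univ. Math. J. \textbf{21} (1971), 193--226.

\bibitem{gewang} Y.~Ge and G.~Wang, \emph{On a fully nonlinear Yamabe problem}, Ann. Sci. \'Ecole Norm. Sup. \textbf{39} (2006), 569--598.

\bibitem{gww} Y.~Ge, G.~Wang and W.~Wei, \emph{Optimal geometric inequalities and fully nonlinear conformal flows}, arXiv:2609.11421.

\bibitem{gw} P.~Guan and G.~Wang, \emph{A fully nonlinear conformal flow on locally conformally flat manifolds}, J. Reine Angew. Math. \textbf{557} (2003), 219--238; arXiv:math/0112256.

\bibitem{han} Z.-C. Han, \emph{A Kazdan--Warner type identity for the $\sigma_k$ curvature}, C. R. Math. Acad. Sci. Paris \textbf{342} (2006), 475--478.

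\bibitem{kh} A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem{lun} A.~Lunardi, \emph{Analytic semigroups and optimal regularity in parabolic problems}, Birkh\"auser, Basel, 1995.

\bibitem{pol} P.~Pol\'a\v cik, \emph{High--dimensional $\omega$--limit sets and chaos in scalar parabolic equations}, J. Differential Equations \textbf{119} (1995), 24--53.

\bibitem{stw} W.~Sheng, N.~S. Trudinger and X.-J. Wang, \emph{The Yamabe problem for higher order curvatures}, J. Differential Geom. \textbf{77} (2007), 515--553.

\bibitem{tb} W.~Tokura and E.~Batista, \emph{Triviality results for compact $k$--Yamabe solitons}, arXiv:2006.00501.

\bibitem{tdl} F.~Torres de Lizaur, \emph{Chaos in the incompressible Euler equation on manifolds of high dimension}, Invent. Math. \textbf{228} (2022), 687--715.

\bibitem{via} J.~Viaclovsky, \emph{Conformal geometry, contact geometry, and the calculus of variations}, Duke Math. J. \textbf{101} (2000), 283--316.

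\bibitem{ye} R.~Ye, \emph{Global existence and convergence of Yamabe flow}, J. Differential Geom. \textbf{39} (1994), 35--50.

\end{thebibliography}

\end{document}
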